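# Variations on the Suslin–Voevodsky Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study the $p$-part of algebraic singular cohomology in characteristic $p$. Let $X$ be a separated scheme of finite type over an algebraically closed field $k$ of characteristic $p>0$. For every integer $m\ge1$, divisible by $p$ or not, we obtain a natural isomorphism of finite groups

$$H^i_t(X/k,\mathbb Z/m)\;\cong\;H^i_S(X,\mathbb Z/m)$$

between the tame cohomology of Hübner and Schmidt and the singular cohomology of Suslin. Finiteness, homotopy invariance and purity for tame cohomology follow. Resolution of singularities is not used.

## 1 Introduction

This paper is concerned with algebraic singular cohomology whose coefficients are not invertible in the ground field.

Let $X$ be a separated scheme of finite type over an algebraically closed field $k$ of characteristic $p>0$. Finite correspondences from the algebraic simplices $\Delta^n$ to $X$ form a chain complex. Its homology and cohomology are the Suslin groups $H_i^S(X,-)$ and $H^i_S(X,-)$.

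A. Suslin and V. Voevodsky [22] proved that for $m$ prime to $p$

$$H^i_{\text{ét}}(X,\mathbb Z/m)\cong H^i_S(X,\mathbb Z/m) \qquad (\dagger)$$

(in positive characteristic one uses alterations, see [8]). For $m=p$ this fails already on the affine line, because of Artin–Schreier coverings.

The case $m=p^r$ was taken up by T. Geisser ([10], §3). Assuming resolution of singularities, he showed that the Suslin groups are finite, vanish above $\dim X$, and are birational invariants of smooth varieties. Geisser and A. Schmidt [11] then constructed a surjection from $H_1^S(X,\mathbb Z/m)$ onto the abelianized tame fundamental group modulo $m$. For $p\mid m$ they proved it bijective under the same assumption.

A candidate for the left side of (†) in all degrees is the tame cohomology of K. Hübner and Schmidt [13], [14]. They proved its purity and homotopy invariance on regular schemes, again assuming resolution. They also constructed a map to Suslin cohomology, which is expected to be bijective. S. Kelly [15] removed resolution from much of the theory of motives, but only after inverting $p$. Our goal is the following result.

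**1.1. Theorem.** *Let $X$ be a separated scheme of finite type over an algebraically closed field $k$ of characteristic $p>0$. For all $m\ge1$ and $i\ge0$ there is an isomorphism of finite groups, natural in $X$,*

$$H^i_t(X/k,\mathbb Z/m)\cong H^i_S(X,\mathbb Z/m).$$

*If $m$ is a power of $p$, both groups vanish for $i>\dim X$ and are isomorphic to $\varinjlim H^i_{\text{ét}}(\overline X,\mathbb Z/m)$, where $\overline X$ runs over the compactifications of $X$.*

**1.2. Corollary.** *Let $X$ be as above. Let $\mathcal F$ be a locally constant sheaf of finite abelian groups that is trivialized by a finite étale tame Galois covering of $X$. Then*

(a) *the groups $H^i_t(X/k,\mathcal F)$ are finite;*

(b) $H^i_t(X/k,\mathcal F)\cong H^i_t(X\times\mathbb A^1/k,\mathcal F)$;

(c) *if $X$ is smooth, $U\subset X$ is dense open and $\mathcal F$ is $p$-primary, then $H^i_t(X/k,\mathcal F)\cong H^i_t(U/k,\mathcal F)$.*

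*Proof.* The Hochschild–Serre spectral sequence of the covering reduces each assertion to constant cyclic coefficients. Now apply Theorem 1.1, together with 2.2.(i) for (b) and Theorem 4.1 for (c). □

**1.3. Corollary.** *For connected $X$ the reciprocity map $H_1^S(X,\mathbb Z/m)\to\pi_1^{t,ab}(X)/m$ of [11] is bijective for every $m$.*

*Proof.* The map is surjective by [11]. Its target is dual to $H^1_t(X/k,\mathbb Z/m)$ by [14], and its source is dual to $H^1_S(X,\mathbb Z/m)$. By Theorem 1.1 the two groups have the same finite order. □

**1.4. Remark.** Our isomorphism is built from Geisser's duality [9], not from the map of [14]. Proposition 8.2 shows that at $p$ any comparison map defined functorially on complexes is an isomorphism as well.

**1.5. Remark.** Sections 3–6 hold over every perfect field. The conditional theorems of [13] and [14] also allow more general base schemes, which we do not treat.

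To prove Theorem 1.1 we show that Suslin cohomology with supports and with $p$-primary coefficients is effaceable in a strong sense. On a smooth scheme it is zero (Theorem 4.1). For an arbitrary $X$, every class supported on the boundary of a compactification dies on a finer compactification (Theorem 6.1). This reduces the problem to proper schemes, which are treated in section 7. Section 8 makes the same reduction for tame cohomology.

Lemma 3.1 resembles the transfer argument of I. Panin and K. Zainoulline ([19], Lemma 3.3), which goes back to Voevodsky and to Ojanguren and Panin. They use a relative curve that is finite over $\mathbb A^1\times\mathcal U$. Its fibre over $0$ is a given section together with a divisor missing the support, and its fibre over $1$ misses the support. This kills a class, but only locally and after enlarging its support.

We take Frobenius as the section and make the fibre over $1$ divisible by $p$. Then the support need not be enlarged. Since Frobenius acts invertibly on the Suslin complex, the groups with supports vanish altogether. Temkin's inseparable local uniformization [23] then takes the place of resolution.

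## 2 Definitions and Notations

**2.1. Notation.** The field $k$ is perfect of characteristic $p>0$. We write $Sch$ for the category of separated $k$-schemes of finite type and $Sm$ for the subcategory of smooth ones.

Let $X\in Sch$ and let $S\in Sm$ be connected. The group $\mathbb Z_{tr}(X)(S)$ is free on the integral closed subschemes of $S\times X$ that are finite and surjective over $S$. The group $z(X)(S)$ is free on those that are quasi-finite and dominant over $S$. We call these generators *prime cycles*. Both $\mathbb Z_{tr}(X)$ and $z(X)$ are presheaves with transfers on $Sm$ ([18], Lectures 2 and 16). They coincide when $X$ is proper.

For a presheaf $Q$ put $A(Q)=Q(\Delta^\bullet)$, and put $A(X)=A(\mathbb Z_{tr}(X))$. Then
$$H_i^S(X,M)=H_i(A(X)\otimes M),\qquad H^i_S(X,M)=H^i\operatorname{Hom}(A(X),M).$$
A complex of free abelian groups is *$p$-acyclic* if it is acyclic modulo $p$. A *$p$-equivalence* is a map whose cone is $p$-acyclic.

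**2.2. Notation.** We use three results of Voevodsky, none of which needs resolution.

(i) The map $A(X\times\mathbb A^1)\to A(X)$ is a quasi-isomorphism ([18], Lecture 2).

(ii) If $X=U\cup U'$ is an open covering, then $A(U\cap U')\to A(U)\oplus A(U')\to A(X)$ is an exact triangle ([24], 4.1.1).

(iii) Let $Z\subset X$ be a closed embedding of smooth schemes of pure codimension $c$. Then $A(X)/A(X-Z)$ is quasi-isomorphic to the complex of sections over $\operatorname{Spec}k$ of the motive $M(Z)(c)[2c]$ ([18], 15.15).

**2.3. Definition.** An *abstract blow-up square* over a scheme $Y$ consists of a closed embedding $Z\to Y$ and a proper morphism $Y'\to Y$ that is an isomorphism over $Y-Z$. Both are required to be finitely presented. The fourth corner is $Z'=Z\times_YY'$.

**2.4. Definition.** A *compactification* of $X\in Sch$ is a schematically dense open embedding of $X$ in a proper $k$-scheme $\overline X$. Compactifications form a cofiltered system, functorial in $X$.

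Fix one in which $\overline X-X$ is the support of an effective Cartier divisor $D$. Its blow-ups with centres supported on $D$ are called *admissible*. They are cofinal among all compactifications ([20], 5.7.12).

**2.5. Definition.** A *boundary pair* $(O,\pi)$ is a local $k$-algebra $O$ with a non-zero-divisor $\pi$, such that every finitely generated ideal containing a power of $\pi$ is principal. These are the $\pi$-valuative rings of [7].

Take a point of the inverse limit of all admissible blow-ups. The colimit of the local rings at its images, together with a local equation of $D$, is a boundary pair. Indeed, an ideal of the above kind extends to some admissible blow-up, where it can be blown up.

Suppose $\pi$ is not a unit, and put $\mathfrak p=\bigcap_n\pi^nO$. If $f\notin\pi^nO$, then the principal ideal $(f,\pi^n)$ is generated by $f$. So $O-\mathfrak p$ is exactly the set of divisors of powers of $\pi$. It follows that

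$$\mathfrak p=\pi\mathfrak p\ \text{ is prime},\qquad O[1/\pi]=O_{\mathfrak p},\qquad V=O/\mathfrak p\ \text{ is a valuation ring in which }\pi\ne0. \tag{1}$$

**2.6. Notation.** The adic space $\operatorname{Spa}(X,k)$ consists of the points $x\in X$ equipped with a valuation of $k(x)$ that is trivial on $k$. Its tame site is formed by the étale morphisms that induce tame extensions of all valued residue fields, with surjective families as coverings [13]. We write $H^i_t(X/k,-)$ for its cohomology.

By [14] this agrees with the cohomology of the tame site of the scheme $X$. It agrees with étale cohomology when $X$ is proper or the coefficients are prime to $p$.

## 3 The Specialization Lemma

**3.1. Lemma.** *Let $Y\in Sm$ and $P=\mathbb Z_{tr}(Y\times\mathbb A^1)/\mathbb Z_{tr}(Y\times\mathbb G_m)$. Let $\delta:\mathbb A^1\to\mathbb A^1$ be the map $t\mapsto t^p$. Then $\mathrm{id}_Y\times\delta$ acts by zero on $H_*(A(P)\otimes\mathbb F_p)$.*

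*Proof.* Let $\mathcal U$ be the affine line with coordinate $t$. Consider the relative curve $\mathcal X\subset\mathbb A^1_u\times\mathbb A^1_\lambda\times\mathcal U$ defined by

$$h=(1-\lambda)(u-t^p)(u-1)^{p-1}+\lambda(u-t)^p=0 .$$

Since $h$ is monic in $u$, the projection $\mathcal X\to\mathbb A^1_\lambda\times\mathcal U$ is finite and flat. It has the following properties.

(a) The fibre over $\lambda=0$ is the graph of $\delta$ plus $(p-1)$ times the divisor $\{u=1\}$.

(b) The fibre over $\lambda=1$ is $p$ times the diagonal $\{u=t\}$.

(c) At $u=0$ one has $h=(-t)^p$. So the locus $\{u=0\}$ of $\mathcal X$ lies over $t=0$.

The transfer along this projection and the function $u$ make $\mathcal X$ a finite correspondence from $\mathbb A^1_\lambda\times\mathcal U$ to $\mathbb A^1_u$. By (c) it carries $\mathbb A^1_\lambda\times\mathbb G_m$ into $\mathbb G_m$. Its product with $\mathrm{id}_Y$ therefore gives a map

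$$\mathbb Z_{tr}(Y\times\mathbb A^1_\lambda\times\mathcal U)/\mathbb Z_{tr}(Y\times\mathbb A^1_\lambda\times\mathbb G_m)\to P .$$

By 2.2.(i) the restrictions to $\lambda=0$ and $\lambda=1$ induce the same endomorphism of $H_*(A(P)\otimes\mathbb F_p)$. The divisor $\{u=1\}$ misses the support $\{u=0\}$, so it acts on $P$ by zero. Hence the first restriction is $\mathrm{id}_Y\times\delta$ by (a). The second is multiplication by $p$ by (b). □

The next lemma will be played off against this one. The same opposition underlies the $p$-divisibility of the $K$-theory of perfect rings [12].

**3.2. Lemma.** *For $X\in Sch$ the relative Frobenius $F_X:X\to X^{(p)}$ induces a quasi-isomorphism $A(X)\to A(X^{(p)})$.*

*Proof.* The field $k$ is perfect and $\Delta^\bullet$ is defined over $\mathbb F_p$. So twisting by the Frobenius of $k$ is an isomorphism of complexes $A(X)\to A(X^{(p)})$, written $W\mapsto W^{(p)}$.

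Let $\psi:\Delta^\bullet\to\Delta^\bullet$ raise all coordinates to the power $p$. Then $F_X\circ W=W^{(p)}\circ\psi$. This can be checked after pulling back to a geometric generic point of $\Delta^n$. There $W$ is a sum of points, and the equality is the naturality of Frobenius.

It remains to see that $\psi^*$ is homotopic to the identity. The formula $t_j\mapsto(1-\lambda)t_j+\lambda t_j^p$ defines a cosimplicial map $\Delta^\bullet\times\mathbb A^1\to\Delta^\bullet$ that joins $\mathrm{id}$ to $\psi$. The two restrictions $Q(\Delta^\bullet\times\mathbb A^1)\to Q(\Delta^\bullet)$ are chain homotopic for any presheaf $Q$ ([18], 2.18). □

## 4 The smooth case of the Effacement Theorem

**4.1. Theorem.** *Let $X\in Sm$ and let $Z\subset X$ be closed and nowhere dense. Then $A(X-Z)\to A(X)$ is a $p$-equivalence.*

*Proof.* First let $X=Y\times\mathbb A^1$ and $Z=Y\times0$. By Lemma 3.2, applied to $X$ and to $X-Z$, the relative Frobenius induces a quasi-isomorphism from $A(X)/A(X-Z)$ to the corresponding complex for $Y^{(p)}$. This Frobenius factors through $\mathrm{id}_Y\times\delta$, which is zero on homology modulo $p$ by Lemma 3.1. So that homology vanishes. By 2.2.(iii), the sections of $M(Y)(1)[2]$ over $\operatorname{Spec}k$ are acyclic modulo $p$.

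Next let $Z$ be smooth of pure codimension $c\ge1$. By the projective bundle formula, $M(Z)(c)[2c]$ is a direct summand of $M(Z\times\mathbb P^{c-1})(1)[2]$. So 2.2.(iii) and the first case give the claim.

In general $Z$ has a finite filtration by closed subsets whose successive differences are smooth and irreducible, because $k$ is perfect. Remove these strata one at a time, starting with a closed one. □

**4.2. Corollary.** *If $Y\in Sm$ is irreducible and rational over $k$, then $A(Y)\to A(\operatorname{Spec}k)\simeq\mathbb Z$ is a $p$-equivalence.*

*Proof.* The scheme $Y$ has a dense open subset in common with an affine space. Apply Theorem 4.1 and 2.2.(i). □

## 5 The Suslin complex and blow-ups

To pass to singular schemes we need descent for blow-ups. Friedlander and Voevodsky ([6], 5.5) derive it from resolution. Modulo $p$ and over the ground field, Corollary 4.2 lets us use toric blow-ups instead. Blowing up the faces of a simplex is a device due to Bloch [4]; see also [16].

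**5.1. Definition.** A presheaf with transfers $Q$ is *killed by blow-ups* if every $s\in Q(\Delta^n)$ admits a non-zero ideal $I\subset\mathcal O(\Delta^n)$ with the following property. If $Y\in Sm$ is irreducible, $f:Y\to\Delta^n$ is birational and $I\mathcal O_Y$ is invertible, then $f^*s=0$.

**5.2. Theorem.** *If $Q$ is killed by blow-ups and $pQ=0$, then $A(Q)$ is acyclic.*

*Proof.* Represent a class in $H_n(A(Q))$ by an element $s\in Q(\Delta^n)$ that vanishes on every face. Choose $I$ as in 5.1. We regard $\Delta^n$ as the complement of the hyperplane $t_0+\dots+t_n=0$ in the toric variety $\mathbb P^n$.

Let $\Sigma$ be a smooth complete fan. Let $Y$ be an open subset of its toric variety $X_\Sigma$ that contains all fixed points. For $\sigma\in\Sigma$ let $Y_\sigma$ be the intersection of $Y$ with the closure of the orbit of $\sigma$. Put
$$\partial Y=\bigcup_{\sigma\ne0}Y_\sigma,\qquad K(Y)=\mathbb Z_{tr}(Y)/\mathbb Z_{tr}(\partial Y).$$

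The presheaf $\mathbb Z_{tr}(\partial\Delta^n)$ is the sum of the presheaves $\mathbb Z_{tr}$ of the faces. So $s$ defines a map $K(\Delta^n)\otimes\mathbb F_p\to Q$, which takes the cycle $\mathrm{id}\in K(\Delta^n)(\Delta^n)$ to $s$.

Write generators of $I$ as $P_j/(\sum t_i)^N$, where the $P_j$ are non-zero forms of degree $N$. Choose a smooth refinement $\Sigma$ of the fan of $\mathbb P^n$ with the following property: for any two monomials $t^\mu,t^\nu$ occurring in the $P_j$, the linear form $\mu-\nu$ does not change sign on any cone.

Let $y$ be a fixed point of $X_\Sigma$. It lies over a vertex of $\Delta^n$. By the choice of $\Sigma$, one of the monomials, say $t^\mu$, is such that all the other quotients $t^\nu/t^\mu$ are regular and vanish at $y$. A generator in which $t^\mu$ occurs then divides all the others at $y$. So $I$ is invertible at $y$.

Let $Y$ be the open subset of the preimage of $\Delta^n$ on which $I$ is invertible. It contains all fixed points, and $s|_Y=0$. Hence the composite $K(Y)\to K(\Delta^n)\to Q$ is zero. By Lemma 5.3 below, the class of $\mathrm{id}$ comes from $H_n(A(K(Y))\otimes\mathbb F_p)$. So the class of $s$ vanishes. □

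**5.3. Lemma.** *The map $A(K(Y))\to A(K(\Delta^n))$ is a $p$-equivalence.*

*Proof.* The map $A(Y)\to A(\Delta^n)$ is a $p$-equivalence by 4.2. We prove the same for the boundaries.

Let $\Sigma^*$ be the poset of non-zero cones. The simplicial presheaf

$$q\longmapsto\bigoplus_{\sigma_0\le\dots\le\sigma_q\ \text{in}\ \Sigma^*}\mathbb Z_{tr}(Y_{\sigma_q})$$

resolves $\mathbb Z_{tr}(\partial Y)$. Indeed, its sections split according to prime cycles. The cones $\sigma\in\Sigma^*$ for which $Y_\sigma$ contains a given prime cycle of $\partial Y$ form a poset with a largest element, and such a poset is contractible.

Each $Y_\sigma$ is smooth, non-empty, irreducible and rational. By 4.2, $A(\partial Y)$ is therefore $p$-equivalent to the chain complex of $\Sigma^*$. The same holds for $\Delta^n$ and the fan $\Sigma_0$ of $\mathbb P^n$.

Under these equivalences, $\partial Y\to\partial\Delta^n$ corresponds to the map $\Sigma^*\to\Sigma_0^*$ that sends a cone to the smallest cone containing it. The preimage of $\{\tau\le\sigma\}$ is the face poset of a subdivided simplex, so it is contractible. By Quillen's Theorem A the map is a homotopy equivalence. □

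**5.4. Corollary.** (a) *For an abstract blow-up square in $Sch$, the total complex of $A(Z')\to A(Z)\oplus A(Y')\to A(Y)$ is $p$-acyclic.*

(b) *For $Z\subset X$ closed, the total complex of $A(z(Z))\to A(z(X))\to A(z(X-Z))$ is $p$-acyclic.*

*Proof.* In both cases the underlying sequence of presheaves is left exact. Let $Q$ be the cokernel on the right. In (a) it is free on the prime cycles $W$ not contained in $Z$ whose strict transform $W'$ in $Y'$ is not finite over the base. In (b) it is free on the prime cycles $W$ whose closure $W'$ in $X$ is not quasi-finite over the base. By Theorem 5.2 it suffices to show that $Q/p$ is killed by blow-ups.

Let $W$ be such a cycle over $\Delta^n$. By the flattening theorem ([20], 5.2.2), there is an ideal $I\neq0$ such that the strict transform of $W'$ over the blow-up of $I$ is flat. Let $f:S\to\Delta^n$ be as in 5.1. Then $f$ factors through this blow-up.

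The pull-back of the flat family to $S$ is integral and quasi-finite, and in case (a) it is finite. It has the same generic fibre as $f^*W$, so it is a prime cycle lifting $f^*W$. Thus $f^*W=0$ in $Q(S)$. For a sum of prime cycles take the product of the ideals. □

## 6 The Effacement Theorem

In this section $M$ is an arbitrary abelian group killed by a power of $p$.

**6.1. Theorem.** *For every $X\in Sch$ the restriction map*
$$\varinjlim_{\overline X}H^i_S(\overline X,M)\longrightarrow H^i_S(X,M)$$
*is bijective.*

We first extend Suslin cochains to schemes that are not of finite type.

**6.2. Definition.** Let $O$ be a $k$-algebra. A *descent functor over $O$* is a contravariant functor $F$ from quasi-compact separated $O$-schemes to cochain complexes in degrees $\ge0$, such that

(i) $H^*F$ takes cofiltered limits with affine transition maps to colimits;

(ii) $F(\emptyset)$ is acyclic, and $F$ has Mayer–Vietoris triangles for coverings by two quasi-compact open subsets;

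(iii) $F$ has Mayer–Vietoris triangles for abstract blow-up squares.

By (i) and (iii), applied with $Y'=\emptyset$, such a functor does not distinguish $Y$ from $Y_{red}$. The homotopy fibre of a map of descent functors is again one.

Put $\mathcal S(Y)=\varinjlim\operatorname{Hom}(A(B),M)$, where the filtered colimit is taken over all morphisms $Y\to B$ with $B\in Sch$. Open coverings and abstract blow-up squares descend to schemes of finite type. So $\mathcal S$ is a descent functor over $k$, by 2.2.(ii) and 5.4.(a).

*Proof of Theorem 6.1.* Fix $\overline X$ and $D$ as in 2.4. For an $\overline X$-scheme $Y$ let $\mathcal K(Y)$ be the homotopy fibre of $\mathcal S(Y)\to\mathcal S(Y\times_{\overline X}X)$. For an open subset $U$ of an admissible blow-up, put $\Phi(U)=\varinjlim\mathcal K(U')$. Here $U'$ runs over the preimages of $U$ in finer admissible blow-ups. We must show that $\Phi(\overline X)$ is acyclic.

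Suppose some $\Phi(U)$ is not acyclic, and let $i$ be the least degree in which this happens for any $U$. Choose $0\ne a\in H^i\Phi(U)$. After refining, we may assume that $a$ comes from $H^i\mathcal K(U)$. By minimality and Mayer–Vietoris, a class in $H^i\Phi$ that vanishes on an open covering is zero.

So for each $U'$, the set of points at whose local ring $a$ is non-zero is non-empty. It is closed by 6.2.(i). These sets form a cofiltered system of non-empty spectral spaces and spectral maps, so their inverse limit has a point. This point gives a boundary pair $(O,\pi)$ with $a\ne0$ in $H^i\mathcal K(O)$. That contradicts Lemma 6.3. □

**6.3. Lemma.** *For a boundary pair $(O,\pi)$, the map $\mathcal S(O)\to\mathcal S(O[1/\pi])$ is a quasi-isomorphism.*

We deduce this from two further lemmas. The first is a form of the known principle that valuation rings detect such functors; compare [3] and [5]. The deduction of 6.3 from it is a special case of the Milnor excision argument of [5].

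**6.4. Lemma.** *Let $F$ be a descent functor over $O$. If $F(W)$ is acyclic for all valuation rings $W$ over $O$, then all values of $F$ are acyclic.*

*Proof.* Suppose not. Take $0\ne a\in H^iF(Y)$ with $i$ least possible. By minimality, a class of degree $i$ is zero if it vanishes on an open covering, or on the parts $Y'$ and $Z$ of an abstract blow-up square.

We may therefore assume $Y$ is affine. By 6.2.(i) and Zorn's lemma, we may also assume that $a$ vanishes on every proper closed subscheme of $Y$. Then $Y$ is integral. Indeed, non-zero functions with $fg=0$ would give an abstract blow-up square with $Y'=\{g=0\}$ and $Z=\{f=0\}$.

Let $\widetilde Y$ be the blow-up of a non-zero finitely generated ideal with zero scheme $Z$. It is a limit of finitely presented closed subschemes of a projective space over $Y$, each of which is isomorphic to $Y$ outside $Z$. Since $a|_Z=0$, the class $a$ is non-zero on each of them. Hence it is non-zero on $\widetilde Y$.

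As in the proof of 6.1, there is a point of $\varprojlim\widetilde Y$ at whose local ring $a$ is non-zero. That local ring is a valuation ring, which is a contradiction. □

**6.5. Lemma.** *Let $W$ be a valuation ring over $k$ and let $0\neq\pi\in W$. Then $\mathcal S(W)\to\mathcal S(W[1/\pi])$ is a quasi-isomorphism.*

*Proof.* Both rings are valuation rings with the same fraction field $L$. So it suffices to treat $\mathcal S(W)\to\mathcal S(L)$. The perfection of a $k$-scheme is a limit along relative Frobenius maps. By Lemma 3.2 we may therefore assume $W$ is perfect.

By inseparable local uniformization ([23], 1.3.2; see also [1]), every finitely generated $k$-subalgebra of a perfect valuation ring lies in a smooth $k$-subalgebra. So $W$ is the filtered union of smooth domains $B$, and $L$ is the filtered union of the rings $B[1/g]$ with $0\ne g\in B$. Each map $\mathcal S(B)\to\mathcal S(B[1/g])$ is a quasi-isomorphism by Theorem 4.1. □

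*Proof of Lemma 6.3.* We may assume $\pi$ is not a unit. Let $\mathfrak p$ and $V$ be as in (1). For an $O$-scheme $Y$ define descent functors over $O$ by

$$\mathcal K(Y)=\operatorname{fib}\big(\mathcal S(Y)\to\mathcal S(Y[1/\pi])\big),\qquad F(Y)=\operatorname{fib}\big(\mathcal K(Y)\to\mathcal K(Y\times_OV)\big).$$

Let $W$ be a valuation ring over $O$. We show that $F(W)$ is acyclic. If $\pi=0$ in $W$, then $\mathfrak pW=0$ and the claim is clear.

Suppose $\pi\neq0$ in $W$. Then $\mathcal K(W)$ is acyclic by 6.5. The ring $W/\mathfrak pW$ is either zero or has as its reduction a valuation ring $W/\mathfrak q$. In the second case $\pi\notin\mathfrak q$. Otherwise some $\pi^n$ would lie in $\mathfrak pW\subset\pi^{n+1}W$, so $\pi$ would be a unit of $W$ and $\mathfrak pW=W$. By 6.5 the complex $\mathcal K(W/\mathfrak pW)$ is acyclic in both cases.

Lemma 6.4 now gives $\mathcal K(O)\simeq\mathcal K(V)$. The latter is acyclic by 6.5. □

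**6.6. Corollary.** *For each $i$ there is a compactification $\overline X$ such that $H_i^S(X,\mathbb F_p)\to H_i^S(\overline X,\mathbb F_p)$ is injective.*

*Proof.* Take $M=H_i^S(X,\mathbb F_p)$. Then $H^i_S(Y,M)=\operatorname{Hom}(H_i^S(Y,\mathbb F_p),M)$ for every $Y\in Sch$. By Theorem 6.1 the identity of $M$ extends to some $\overline X$. This extension is a retraction of the map in question. □

## 7 Suslin cohomology of proper schemes

From now on $k$ is algebraically closed and $\Lambda=\mathbb Z/p^r$. Let $z_0(X,\bullet)$ be Bloch's complex, formed by the $n$-dimensional cycles on $X\times\Delta^n$ that meet the faces properly. It contains $A(z(X))$. We use the following results.

(i) The inclusion $A(z(X))\subset z_0(X,\bullet)$ is a quasi-isomorphism if $X$ is affine and equidimensional ([21], Theorem 2.1).

(ii) For $Z\subset X$ closed, $z_0(Z,\bullet)\to z_0(X,\bullet)\to z_0(X-Z,\bullet)$ is an exact triangle ([4], [16]).

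(iii) For proper $X$ there is a perfect pairing of finite groups between $H_i(z_0(X,\bullet)\otimes\Lambda)$ and $H^i_{\text{ét}}(X,\Lambda)$. Push-forward of cycles is adjoint to pull-back in cohomology [9].

**7.1. Proposition.** *For proper $X$ there is a natural isomorphism of finite groups $H^i_S(X,\Lambda)\cong H^i_{\text{ét}}(X,\Lambda)$.*

*Proof.* We claim that $A(z(X))\to z_0(X,\bullet)$ is a $p$-equivalence for every $X\in Sch$. If $X$ is non-empty, choose an irreducible affine open subset $U$ with complement $Z$. The claim holds for $U$ by (i), and for $Z$ by noetherian induction. It follows for $X$ from (ii) and 5.4.(b).

For proper $X$ we have $z(X)=\mathbb Z_{tr}(X)$. Hence $H_i^S(X,\Lambda)\cong H_i(z_0(X,\bullet)\otimes\Lambda)$, compatibly with push-forward. The ring $\Lambda$ is self-injective, so $H^i_S(X,\Lambda)$ is the dual of this group. Now apply (iii). □

## 8 Tame cohomology and compactifications

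It remains to prove the analogue of Theorem 6.1 on the tame side.

**8.1. Lemma.** *For $X\in Sch$ the natural map $\varinjlim H^i_{\text{ét}}(\overline X,\Lambda)\to H^i_t(X/k,\Lambda)$ is bijective.*

*Proof.* Each compactification gives a morphism of sites $c:\operatorname{Spa}(X,k)_t\to\overline X_{\text{ét}}$. It pulls an étale $\overline X$-scheme $Y$ back to $\operatorname{Spa}(Y\times_{\overline X}X,Y)$. Consider the inverse limit of the étale topoi of the admissible blow-ups. Its cohomology is the colimit of their cohomology (SGA 4, VI.8.7). So it suffices to show that $\Lambda\to Rc_*\Lambda$ becomes an isomorphism on the stalks of this limit.

Tame cohomology commutes with filtered colimits of affinoid rings [13]. Hence such a stalk is the tame cohomology of $\operatorname{Spa}(R,O^{sh})$, where $(O,\pi)$ is a boundary pair and $R=O^{sh}[1/\pi]$.

We claim that $R$ is a henselian local ring, and that $O^{sh}$ is the preimage of a strictly henselian valuation ring of its residue field $\kappa$. If $\pi$ is a unit this is clear, with the trivial valuation. Otherwise (1) shows that $\mathfrak pO^{sh}$ is an ideal of $R$, that $O^{sh}/\mathfrak pO^{sh}=V^{sh}$, and that $R/\mathfrak pO^{sh}$ is the fraction field of $V^{sh}$. The ideal $\mathfrak pO^{sh}$ is henselian in $O^{sh}$. This property depends only on the ideal as a ring without unit, so it also holds in $R$. The claim follows.

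Thus the point given by the valued field $\kappa$ has no open neighbourhood in $\operatorname{Spa}(R,O^{sh})$ except the whole space. Since $R$ is henselian, every tame covering is refined by the finite étale covering attached to a finite tame Galois extension of $\kappa$. This covering is a space of the same kind.

The stalk is therefore the cohomology of the tame Galois group of $\kappa$. The valuation ring is strictly henselian, so this group has order prime to $p$. Its cohomology with coefficients in $\Lambda$ is $\Lambda$ in degree $0$ and vanishes in positive degrees. □

*Proof of Theorem 1.1.* For $m$ prime to $p$, combine (†) with 2.6. By the Chinese remainder theorem it remains to treat $m=p^r$. Lemma 8.1, Proposition 7.1 and Theorem 6.1 give natural isomorphisms

$$H^i_t(X/k,\Lambda)\cong\varinjlim H^i_{\text{ét}}(\overline X,\Lambda)\cong\varinjlim H^i_S(\overline X,\Lambda)\cong H^i_S(X,\Lambda).$$

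The groups $H_i^S(X,\mathbb F_p)$ are finite by 6.6 and 7.1. Hence so are their duals, and by induction on $r$ so are the groups $H^i_S(X,\Lambda)$. Finally, $H^i_{\text{ét}}(\overline X,\Lambda)=0$ for $i>\dim\overline X=\dim X$, because $\overline X$ is proper (SGA 4, X.5). □

**8.2. Proposition.** *Let $\beta:R\Gamma_t(-/k,\Lambda)\to\operatorname{Hom}(A(-),\Lambda)$ be a morphism in the derived category of presheaves on $Sch$. If $\beta$ is bijective on $H^0$ of $\operatorname{Spec}k$, then it is an isomorphism.*

*Proof.* By 6.1 and 8.1 it suffices to treat proper $X$. By 7.1 the two groups in each degree have the same finite order, so injectivity is enough. We use induction on the degree $i$. For $i=0$, restrict to the $k$-points of $X$.

Let $i>0$ and let $a\in H^i_{\text{ét}}(X,\Lambda)$ satisfy $\beta(a)=0$. By a theorem of Bhatt [2], $a$ is killed by a finite surjective morphism $Y_0\to X$. Let $Y_\bullet$ be its Čech nerve. By cohomological descent, $a$ comes from a class $a'$ in $H^i(\operatorname{Tot}\tau^{<i}R\Gamma_{\text{ét}}(Y_\bullet,\Lambda))$.

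By induction, $\beta$ identifies this group with $H^i(\operatorname{Tot}\tau^{<i}\operatorname{Hom}(A(Y_\bullet),\Lambda))$. The latter injects into $H^i(\operatorname{Tot}\operatorname{Hom}(A(Y_\bullet),\Lambda))$, since the totalization of $\tau^{\ge i}$ has no cohomology in degree $i-1$. The image of $a'$ there is the pull-back of $\beta(a)=0$. So $a'=0$ and $a=0$. □
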